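\documentclass[a4paper,10pt,leqno]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem*{assum}{Assumptions (A)}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\title{The sharp averaging lemma for Vlasov equations with a rough force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\renewcommand{\contentsname}{Summary}

\begin{abstract}
We determine the regularity of the velocity averages of bounded solutions of Vlasov equations with a force in $L^2_tH^s_x$, $s\geq0$. The averages gain any number of derivatives smaller than $\min(\frac{1+s}{3},\frac12)$, and this exponent is optimal. For square integrable forces, and in particular for bounded weak solutions of the Vlasov-Maxwell system, the gain is thus almost $1/3$, in place of the $1/4$ given by the lemma of DiPerna and Lions.
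\end{abstract}

\tableofcontents

\section{Introduction and main result}

\subsection{Context and notations}

Let $d\geq1$ and $\T^d=\R^d/2\pi\Z^d$. We consider distributional solutions on $(0,T)\times\T^d\times\R^d$ of
\begin{equation}\label{V}
\partial_tf+v\cdot\nabla_xf+\Div_v(Ff)=g,\qquad F(t,x,v)=\Phi(v)E(t,x).
\end{equation}
The field $E$ takes values in $\R^n$ and $\Phi(v)$ is a $d\times n$ matrix. The main example is $\Phi=\mathrm{Id}$, $g=0$. The Lorentz force is also of this form, with $n=6$. The question is how smooth the velocity averages
\begin{equation*}
\rho_\psi(t,x)=\int_{\R^d}f(t,x,v)\psi(v)\,dv,\qquad \psi\in C^1_c(\R^d),
\end{equation*}
must be when no regularity is assumed on $f$. Without a force they gain half a derivative \cite{GLPS}. With a square integrable force and a bounded $f$ they gain a quarter of a derivative, by the lemma on which DiPerna and Lions based their theory of the Vlasov-Maxwell system \cite{DL}. The aim of this article is to find the optimal exponent.

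\bigbreak
The letters $\lambda,\mu$ denote dyadic frequencies $1,2,4,\dots$. For $\lambda\geq2$, $P_\lambda$ is the projection on the spatial Fourier modes $\lambda/2<|k|\leq\lambda$, and $P_1$ is the projection on $|k|\leq1$. We write $\norm{\cdot}$ for the norm of $L^2_{t,x}$, $B_R$ for the closed ball of radius $R$ in $\R^d$, and $\osc_Jw=\sup_{t,t'\in J}|w(t)-w(t')|$. We set
\begin{equation*}
\sigma(s)=\min\Big(\frac{1+s}{3},\frac12\Big).
\end{equation*}

\begin{assum}
The matrix $\Phi$ is of class $C^1$, and $E\in L^2((0,T),H^s(\T^d))$ for some $s\geq0$. For every $R$, the function $f$ is bounded and $g$ is a finite measure on $(0,T)\times\T^d\times B_R$.
\end{assum}

\begin{theorem}\label{T1}
Let $f$ solve \eqref{V} under Assumptions (A). Then $\rho_\psi\in L^2((0,T),H^\sigma(\T^d))$ for every $\psi\in C^1_c(\R^d)$ and every $\sigma<\sigma(s)$.
\end{theorem}

\begin{theorem}\label{T2}
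Let $s\geq0$, $\Phi=\mathrm{Id}$ and $g=0$. There exist $E\in L^2((0,1),H^s(\T^d))$ and a bounded solution $f\geq0$ of \eqref{V}, compactly supported in $v$, such that $\int f\,dv\notin L^2((0,1),H^\sigma(\T^d))$ for every $\sigma>\sigma(s)$.
\end{theorem}

\begin{Rem}\label{Rloc}
Theorem \ref{T1} is local, since multiplying $f$ by a cutoff in $x$ only changes $g$. It therefore holds on $\R^d$ with local spaces. When $g=0$ it also gives the same regularity in time, locally. Indeed $\partial_t\rho_\psi+\Div_x\rho_{v\psi}\in L^2_{t,x}$, which controls the region where the time frequency exceeds $1+|k|$.
\end{Rem}

\begin{Rem}
We do not treat the endpoint $\sigma=\sigma(s)$. For $s<1/2$ the field of Theorem \ref{T2} is unbounded, so we make no claim of optimality within bounded fields, nor within self-consistent ones.
\end{Rem}

Here are three consequences for nonlinear systems, in which $g=0$ and $\rho=\int f\,dv$.

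\begin{cor}\label{C1}
Let $f$ be a bounded weak solution of one of the following systems.
\begin{enumerate}
\item The Vlasov-Maxwell system, with a square integrable electromagnetic field. Then $\rho_\psi\in H^\sigma_{loc}$ in $(t,x)$ for all $\sigma<1/3$.
\item The Vlasov-Poisson system in dimension three, with $f\geq0$ of bounded mass and kinetic energy. Then $\rho_\psi\in H^\sigma_{loc}$ in $(t,x)$ for all $\sigma<1/2$.
\item The singular Vlasov system on $\T^d$, where $F=E=-\nabla U*\rho$ and $|\widehat U(k)|\leq C|k|^{-\alpha}$, $\alpha>0$. Assume that $f$ is compactly supported in $v$ and that $E\in L^2_{t,x}$, the latter being automatic for $\alpha\geq1$. Then $\rho\in L^2_tH^\sigma_x$ for all $\sigma<\frac12\min(\alpha,1)$.
\end{enumerate}
\end{cor}

\bigbreak
Let us compare with earlier work, according to the regularity of the force. For smooth forces, Berthelin and Junca \cite{BJ} recovered the gain of free transport by a change of variables.

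For less regular forces, the usual method treats $\Div_v(Ff)$ as a source. This gives $1/4$ when $f,Ff\in L^2$ \cite{DL}. See \cite{DLM,JLT} for other integrability exponents and other proofs, and \cite{Li,DP} for optimality with general sources. The same exponent is behind the condition on $\alpha$ in the local theory of Choi and Jeong \cite{ChJ} for the third system above, whose threshold is $3/4$.

No argument based only on the $L^2$ norms of $f$ and $Ff$ can do better. To see it, take $d=1$, $F=-\sin(\lambda x)$, and let $f$ be the indicator of $\{\lambda v^2\leq2\cos(\lambda x)\}$. This is a stationary solution whose $L^2$ norm is of order $\lambda^{-1/4}$, while $\norm{P_\lambda\rho}$ is of order $\lambda^{-1/2}$. In this example, however, the force traps only a thin layer of velocities. Theorem \ref{T1} reflects the fact that a field $E(t,x)$ of given size cannot resonate that strongly with all velocities at once. To our knowledge, it is the first improvement of the exponent $1/4$ for general square integrable, or even bounded, forces.

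Finally, the flow of \eqref{V} is known to be well defined for autonomous bounded forces in $H^{3/4}$, by a theorem of Champagnat and Jabin \cite{CJ}. We need no flow, and Theorem \ref{T1} applies to every bounded weak solution.

\subsection{Sketch of the proof}

Our starting point is the operator
\begin{equation*}
K_G(H)(t,x)=\int_0^t\int_{\R^d}(\nabla_xH)(t',x-(t-t')v)\cdot G(t,t',x,v)\,dv\,dt'
\end{equation*}
of Han-Kwan and Rousset \cite{HKR}. It loses no derivative when $G$ is smooth, thanks to the joint integration in time and velocity. Chaub \cite{Ch} observed that any extra regularity of the field turns this bound into a small factor, which closes a bootstrap. He thus obtained local well-posedness for all $\alpha>0$, beyond the range of the standard averaging lemmas.

We use the same cancellation, again inside a bootstrap, but for weak solutions. We represent $f$ by a measure on trajectories $\gamma$ and study
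\begin{equation*}
Y_JG(\gamma)=\int_JG(t,\gamma(t))\,dt.
\end{equation*}
For straight lines, $Y_J^*Y_J$ is an operator of the type of $K_G$ without its gradient. Hence $Y_J$ gains a factor $\lambda^{-1/2}$ at frequency $\lambda$.

Suppose that a typical trajectory can be cut into $\nu_\lambda$ pieces that are straight up to an error $1/\lambda$. Then we expect
\begin{equation*}
\norm{P_\lambda\rho}^2\lesssim\nu_\lambda/\lambda .
\end{equation*}
A cut is needed when the velocity has changed by about $\nu_\lambda/\lambda$, so these changes add up to $\nu_\lambda^2/\lambda$. Bounding them by $\int|F|\,dt$ gives $\nu_\lambda\lesssim\lambda^{1/2}$, and the exponent $1/4$. But each change of velocity is itself an average of the force along a piece, and enjoys the same gain. If only the frequency $\lambda$ of the force mattered, we would get
\begin{equation*}
\nu_\lambda^2/\lambda\lesssim(\nu_\lambda/\lambda)^{1/2}\lambda^{-s},\qquad\text{that is}\qquad\nu_\lambda\lesssim\lambda^{(1-2s)/3}.
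\end{equation*}
This is the scaling of resonance broadening in plasma physics \cite{Du}, and it gives $\sigma(s)$.

The obstacle is that the low frequencies of the force bend a trajectory by $1/\lambda$ in time $\lambda^{-1/2}$. However, they bend neighbouring trajectories in almost the same way. The key Proposition \ref{key} shows that the gain $\lambda^{-1/2}$ survives, up to an arbitrarily small power, as soon as the \emph{relative} motion of neighbouring curves is almost uniform.

Comparing two trajectories by integrating the oscillations of the force along them is an idea of \cite{CJ}, which builds on \cite{CDL}. Time intervals that depend on the frequency are familiar from Strichartz estimates with rough coefficients \cite{BC,Ta}. Sections 2, 3 and 4 contain the proof of Theorem \ref{T1}. Theorem \ref{T2} and Corollary \ref{C1} are proved in Section 5.

\section{Beginning of the proof of Theorem 1}

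\subsection{Preliminary lemmas}

We may assume that $0\leq s\leq1/2$. Let $\psi_1\in C^1_c$ be non-negative and equal to $1$ on the support of $\psi$. The function $f\psi+\norm{f\psi}_{L^\infty}\psi_1$ is non-negative, and it solves \eqref{V} with another finite measure $g$. Its density differs from $\rho_\psi$ by a constant.

Next we split $(0,T)$ into intervals of length at most $1$, and extend $f$ and $E$ by zero outside one of them. This again adds a finite measure to $g$, as one sees by using smooth time cutoffs of bounded total variation. After a normalization, we are reduced to estimating $\rho=\int f\,dv$ when
\begin{equation*}
0\leq f\leq1,\qquad \operatorname{supp}f\subset[0,1]\times\T^d\times B_R,
\end{equation*}
and \eqref{V} holds for $t\in\R$ with a finite measure $g$. We fix a Borel representative of $E$.

\bigbreak
We use Smirnov's decomposition theorem \cite{Sm}, in the form given in \cite[Section 3]{BB}. Let $f\geq0$ be integrable and compactly supported in $\R\times\R^m$. Let $b$ be a Borel vector field such that $f|b|$ is integrable and $\partial_tf+\Div(bf)$ is a finite measure. Then there is a finite measure $\eta$ on absolutely continuous integral curves $z$ of $b$, each defined on its own bounded open interval $I_z$, such that
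\begin{equation*}
\int\zeta f\,dt\,dz=\int\!\!\int_{I_z}\zeta(t,z(t))\,dt\,d\eta
\end{equation*}
for every Borel function $\zeta\geq0$.

\begin{lemma}\label{rep}
There is a finite measure $\eta$ on curves $\gamma:I_\gamma\to\T^d$, with $I_\gamma\subset(0,1)$ an open interval, which has the following properties.
\begin{itemize}
\item The velocity $\dot\gamma$ is absolutely continuous, $|\dot\gamma|\leq R$, and $\ddot\gamma=\Phi(\dot\gamma)E(t,\gamma)$ almost everywhere.
\item For every $t$, the image of $\eta$ restricted to $\{\gamma:t\in I_\gamma\}$ under $\gamma\mapsto(\gamma(t),\dot\gamma(t))$ is at most the Lebesgue measure.
\item For every $G\in L^2((0,1)\times\T^d)$,
\begin{equation}\label{dual}
\int\rho\,G\,dt\,dx=\int\!\!\int_{I_\gamma}G(t,\gamma(t))\,dt\,d\eta,\qquad
\int\!\!\int_{I_\gamma}|G(t,\gamma(t))|^2dt\,d\eta\leq|B_R|\,\norm{G}^2.
\end{equation}
\end{itemize}
\end{lemma}

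\begin{proof}
Apply the theorem with $b=(v,F)$, after a partition of unity in $x$. This gives all the statements, except that the second one is obtained only for almost every $t$. Let $\zeta\geq0$ be continuous and compactly supported. By Fatou's lemma, $t\mapsto\int\mathbf 1_{I_\gamma}(t)\zeta(\gamma(t),\dot\gamma(t))\,d\eta$ is lower semicontinuous. It is at most $\int\zeta$ almost everywhere, hence everywhere.
\end{proof}

From now on, integrals along $\gamma$ over an interval $J$ are taken over $J\cap I_\gamma$. For a scalar or vector valued $G$ we write
\begin{equation*}
Y_JG(\gamma)=\int_JG(t,\gamma(t))\,dt,\qquad \overline Y_JG(\gamma)=\sup_{J'\subset J}|Y_{J'}G(\gamma)|,
\end{equation*}
where the supremum is over subintervals. For $u\in C^1(J,\R^d)$ we set
\begin{equation*}
\norm{u}_J=\sup_J|u|+|J|\sup_J|\dot u|.
\end{equation*}
The next lemma describes the effect of a small displacement of the curve. Here $\beta\in\mathbb N^d$, and $\partial^\beta$ acts on $x$.

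\begin{lemma}\label{shift}
Let $G=P_\mu G\in L^2_{t,x}$, let $\gamma$ be continuous on $J=[t_0,t_1]$, and let $\norm{u}_J\leq a$. Then
\begin{equation*}
|Y_JG(\gamma+u)-Y_JG(\gamma)|\leq\sum_{\beta\neq0}\frac{a^{|\beta|}}{\beta!}\Big(|Y_J\partial^\beta G(\gamma)|+\frac{|\beta|}{|J|}\int_J|Y_{[t_0,t]}\partial^\beta G(\gamma)|\,dt\Big).
\end{equation*}
\end{lemma}

\begin{proof}
Since $G(t,\cdot)$ is a trigonometric polynomial, we may integrate its Taylor series $\sum_\beta\partial^\beta G(t,\gamma)u^\beta/\beta!$ term by term. In each term we integrate by parts in time, and use $|u^\beta|\leq a^{|\beta|}$ and $|\partial_tu^\beta|\leq|\beta|a^{|\beta|}/|J|$.
\end{proof}

\subsection{Setting up the bootstrap}

We fix $\eps\in(0,1/10)$ and put
\begin{equation*}
\delta=\delta_\lambda=\lambda^{\eps-1}.
\end{equation*}
The constants implied by $\lesssim$ may depend on $d,s,\eps,R,\Phi$, on the norm of $E$ and on the mass of $\eta$. They never depend on the frequencies.

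\begin{definition}
A family $\Gamma\subset C^1(I,\T^d)$ is \emph{$(a,\lambda)$-rigid} on $I$ if the following holds for all $\gamma,\gamma'\in\Gamma$ and all compact intervals $J\subset I$. Whenever $\gamma'=\gamma+u$ on $J$ with $\norm{u}_J\leq a$, one has
\begin{equation*}
|J|\,\osc_J\dot u\leq1/\lambda.
\end{equation*}
\end{definition}

Rigidity can be checked on one trajectory at a time. Let $E_\mu=P_\mu E$, $E_>=E-\sum_{\mu\leq1/\delta}E_\mu$ and $c_\beta=(1+|\beta|)/\beta!$, so that $\sum_\beta c_\beta<\infty$. We define
\begin{gather*}
A_{\mu,J}(\gamma)=\sum_\beta c_\beta\,\mu^{-|\beta|}\,\overline Y_J\partial^\beta E_\mu(\gamma),\qquad M_J(\gamma)=\int_J|E(t,\gamma(t))|\,dt,\\
\Theta_{\lambda,J}(\gamma)=\sum_{\mu\leq1/\delta}\mu\delta\,A_{\mu,J}(\gamma)+\overline Y_JE_>(\gamma).
\end{gather*}
These quantities increase with $J$. Given a constant $c_0>0$, we say that a compact interval $I$ is \emph{good} for $(\gamma,\lambda)$ if
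\begin{equation}\label{good}
I\subset I_\gamma,\qquad M_I(\gamma)\leq c_0\lambda^{-\eps},\qquad |I|\,\Theta_{\lambda,I}(\gamma)\leq c_0/\lambda.
\end{equation}

\begin{lemma}\label{two}
There is $c_0\in(0,1]$, depending only on $\Phi$ and $R$, such that for all $I$ and $\lambda$ the trajectories for which $I$ is good form a $(\delta,\lambda)$-rigid family on $I$.
\end{lemma}

\begin{proof}
Let $\gamma$ and $\gamma'=\gamma+u$ be two such trajectories, with $\norm{u}_J\leq\delta$ and $J\subset I$. Put $h(t)=E(t,\gamma'(t))-E(t,\gamma(t))$. For $\mu\delta\leq1$ and $\beta\neq0$ we have $\delta^{|\beta|}\leq\mu\delta\,\mu^{-|\beta|}$. So Lemma \ref{shift} bounds the contribution of $E_\mu$ to the integral of $h$ over any subinterval $J'\subset J$ by $\mu\delta A_{\mu,J}(\gamma)$. Estimating $E_>$ separately on each curve, we get
\begin{equation*}
\Big|\int_{J'}h\,dt\Big|\leq\Theta_{\lambda,I}(\gamma)+\Theta_{\lambda,I}(\gamma')\leq\frac{2c_0}{\lambda|I|}.
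\end{equation*}
Now
\begin{equation*}
\ddot u=\Phi(\dot\gamma')h+\big(\Phi(\dot\gamma')-\Phi(\dot\gamma)\big)E(t,\gamma).
\end{equation*}
As $M_I(\gamma')\leq1$, the supremum and the total variation of $\Phi(\dot\gamma')$ on $J$ are bounded by a constant. We integrate by parts in the first term, and use $|\dot u|\leq\delta/|J|$ in the second. This gives
\begin{equation*}
|J|\,\osc_J\dot u\leq C\big(c_0/\lambda+\delta M_I(\gamma)\big)\leq2Cc_0/\lambda,
\end{equation*}
and it suffices to take $2Cc_0\leq1$.
\end{proof}

Let $\mathcal D_j$ be the set of closed dyadic subintervals of $[0,1]$ of length $2^{-j}$. For each $\gamma$ and $\lambda$ we run the following procedure, starting from $[0,1]$. An interval that does not meet $I_\gamma$ is discarded. An interval that meets $I_\gamma$ is kept if it is good or has length $1/\lambda$, and is cut in two halves otherwise.

The kept intervals cover $I_\gamma$ and do not overlap. We call this collection $\mathcal P_\lambda(\gamma)$. The quantity on which we bootstrap is
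\begin{equation*}
\nu_\lambda=\int n_\lambda\,d\eta,\qquad n_\lambda(\gamma)=\#\mathcal P_\lambda(\gamma).
\end{equation*}
For $2^j<\lambda$, let $\mathcal B_j(\gamma)$ be the set of intervals of $\mathcal D_j$ that are cut, are contained in $I_\gamma$, and violate the last condition in \eqref{good}. Each of them contains a kept interval, so $\#\mathcal B_j\leq n_\lambda$. We put
\begin{equation*}
w_\lambda=\max_j\int\sum_{I\in\mathcal B_j(\gamma)}\Theta_{\lambda,I}(\gamma)\,d\eta,\qquad w_1=0.
\end{equation*}

\begin{lemma}\label{count}
We have
\begin{equation}\label{nuw}
\nu_\lambda^2\lesssim\lambda^{3\eps}+\lambda^{1+\eps}w_\lambda,
\end{equation}
and $\nu_\lambda\lesssim\lambda^{1/2+\eps}$.
\end{lemma}

\begin{proof}
The number $n_\lambda$ is at most one plus the number of cuts. In generation $j$, at most two of the intervals that are cut are not contained in $I_\gamma$. At most $\lambda^\eps M_{[0,1]}(\gamma)/c_0$ of them violate the second condition in \eqref{good}. The others belong to $\mathcal B_j$. As $\#\mathcal B_j\leq2^j$,
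\begin{equation*}
(\#\mathcal B_j)^2\leq2^j\,\#\mathcal B_j\leq\frac{\lambda}{c_0}\sum_{I\in\mathcal B_j}\Theta_{\lambda,I}.
\end{equation*}
We integrate in $\gamma$, using \eqref{dual} and the Cauchy-Schwarz inequality, and we sum over $j$. This yields $\nu_\lambda\lesssim\log(2\lambda)\big(\lambda^\eps+(\lambda w_\lambda)^{1/2}\big)$, hence \eqref{nuw}.

For the second bound we use $\sum_{I\in\mathcal B_j}\overline Y_IG\leq\int_{I_\gamma}|G(t,\gamma(t))|\,dt$, together with \eqref{dual} and $\norm{\partial^\beta E_\mu}\leq\mu^{|\beta|}\norm{E}$. Since $\sum_{\mu\leq1/\delta}\mu\delta\leq2$, we find $w_\lambda\lesssim1$.
\end{proof}

\section{Estimates of the density term}

\subsection{The average operator along a rigid family}

The next proposition does not involve the equation. We say that a measure on $C^1(I,\T^d)$ has \emph{compression at most $D$} if, for every $t\in I$, its image under $\gamma\mapsto(\gamma(t),\dot\gamma(t))$ is at most $D\,dx\,dv$.

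\begin{prop}\label{key}
Let $I\subset[0,1]$ be a compact interval. Let $\pi$ be a measure with compression at most $1$, carried by a $(\delta,\lambda)$-rigid family $\Gamma$ of curves on $I$ with speed at most $R$. Then, for every $G=P_\lambda G$,
\begin{equation}\label{keyest}
\norm{Y_IG}_{L^2(\pi)}\leq C\delta^{1/2}\norm{G}_{L^2(I\times\T^d)},
\end{equation}
where $C$ depends only on $d$, $\eps$ and $R$.
\end{prop}

The proof occupies this subsection and the next three. It is an induction on the length of $I$. Put $L=\lambda^{\eps/2}$, and consider the following statement.

\medskip
\noindent$(H_k)$ \emph{For all $c\in(0,1]$ and $R>0$, estimate \eqref{keyest} holds for $(c\delta,\lambda)$-rigid families and intervals with $|I|\leq\delta L^k$, with a constant depending only on $d,\eps,k,c,R$.}
\medskip

Since $\delta L^k\geq1$ for $k\geq2/\eps$, finitely many steps are enough. The Cauchy-Schwarz inequality gives
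\begin{equation*}
\norm{Y_IG}^2_{L^2(\pi)}\leq|B_R|\,|I|\,\norm{G}^2_{L^2(I\times\T^d)}.
\end{equation*}
This proves $(H_0)$, and it also settles any bounded range of $\lambda$.

We now assume $(H_k)$ and prove $(H_{k+1})$. Write $I=[t_0,t_0+\tau]$ and $r=c\delta/100$. We may suppose that
\begin{equation*}
\delta<\tau\leq\delta L^{k+1},\qquad r\geq1/\lambda.
\end{equation*}
Constants $C$ may depend on $d,\eps,k,c,R$, and $G$ is taken to vanish for $t\notin I$.

\subsection{Straightening the relative motion}

Let $\gamma,\gamma'\in\Gamma$, and write $\gamma'=\gamma+u$ on $I$. We claim that
\begin{equation}\label{cont}
|u(t_*)|+\tau|\dot u(t_*)|\leq20r\ \text{ for some }t_*\in I\quad\Longrightarrow\quad\tau\,\osc_I\dot u\leq1/\lambda.
\end{equation}
Indeed, let $J\subset I$ contain $t_*$ and satisfy $\norm{u}_J\leq100r$. By rigidity, $|J|\sup_J|\dot u|\leq\tau|\dot u(t_*)|+r$, and therefore $\norm{u}_J\leq42r$. As $\norm{u}_J$ depends continuously on $J$, we can enlarge $J$ from $\{t_*\}$ up to $I$. This proves \eqref{cont}.

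We equip the phase space with the distance $|x-x'|+\tau|v-v'|$. Choose curves $\gamma_i\in\Gamma$ whose states at time $t_0$ form a maximal $r$-separated set. There are finitely many of them. We introduce the model curves
\begin{equation*}
\gamma_i^{y,w}(t)=\gamma_i(t)+y+(t-t_0)w,\qquad(y,w)\in Q=\{|y|+\tau|w|\leq2r\}.
\end{equation*}
Let $\chi(y,w)=\chi_0(y/r,\tau w/r)$. Here $\chi_0$ is a fixed smooth function with values in $[0,1]$, equal to $1$ on $\{|y|+|w|\leq1\}$ and supported in $\{|y|+|w|\leq2\}$. We define two measures on curves by
\begin{equation*}
\int\zeta\,d\widetilde\pi=\sum_i\int\zeta(\gamma_i^{y,w})\chi(y,w)\,dy\,dw,\qquad
\int\zeta\,d\pi^\sharp=\sum_i\int_Q\zeta(\gamma_i^{y,w})\,dy\,dw.
\end{equation*}
Thus $\widetilde\pi\leq\pi^\sharp$.

\begin{lemma}\label{model}
The model curves have speed at most $R+1$ and form a $(c\delta/2,\lambda)$-rigid family on $I$. The compression of $\pi^\sharp$ is bounded by a constant depending only on $d$.
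\end{lemma}

\begin{proof}
We have $|w|\leq2r/\tau\leq1$. The affine function $\ell(t)=y+(t-t_0)w$ satisfies $\norm{\ell}_J\leq4r$ for $J\subset I$. Adding two such functions to $u$ changes $\norm{u}_J$ by at most $8r\leq c\delta/2$, and does not change $\osc_J\dot u$. This proves the rigidity.

Fix $t\in I$. For each $i$, the map sending $(y,w)\in Q$ to the state of $\gamma_i^{y,w}$ at time $t$ is injective and preserves volume. Its image lies within distance $4r$ of the state of $\gamma_i$.

Suppose that the images for $i$ and $i'$ meet. Then $\gamma_{i'}=\gamma_i+u$ with $|u(t)|+\tau|\dot u(t)|\leq8r$. By \eqref{cont}, $\tau|\dot u|\leq9r$ on $I$, and so $|u(t_0)|+\tau|\dot u(t_0)|\leq26r$. The states at time $t_0$ are $r$-separated. Hence, for given $i$, the number of such $i'$ is bounded in terms of $d$.
\end{proof}

\subsection{Orthogonality in time}

\begin{lemma}\label{orth}
For every $G=P_\lambda G$, we have $\norm{Y_IG}_{L^2(\widetilde\pi)}\leq C\delta^{1/2}\norm{G}$.
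\end{lemma}

\begin{proof}
Cut $I$ into $\lceil L\rceil$ consecutive intervals $I_j$ of equal length, which is at most $\delta L^k$. By Lemma \ref{model}, we may apply $(H_k)$ to a constant multiple of $\pi^\sharp$ on each $I_j$. Therefore
\begin{equation*}
\sum_{|j-j'|\leq1}\big|\langle Y_{I_j}G,Y_{I_{j'}}G\rangle_{L^2(\widetilde\pi)}\big|\leq3\sum_j\norm{Y_{I_j}G}^2_{L^2(\pi^\sharp)}\leq C\delta\norm{G}^2.
\end{equation*}
The other terms are integrals, over times with $|t-t'|\geq\tau/(2L)$, of
\begin{equation*}
\mathcal I(t,t')=\sum_i\int G(t,\gamma_i^{y,w}(t))\cdot G(t',\gamma_i^{y,w}(t'))\,\chi(y,w)\,dy\,dw.
\end{equation*}
Here we use the cancellation that makes $K_G$ bounded. For $1\leq l\leq d$, the operator
\begin{equation*}
D_l=\frac{1}{t-t'}\big(\partial_{w_l}-(t'-t_0)\partial_{y_l}\big)
\end{equation*}
has constant coefficients in $(y,w)$. It acts as $\partial_{x_l}$ on functions of $\gamma_i^{y,w}(t)$, and it annihilates functions of $\gamma_i^{y,w}(t')$.

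Fix an integer $N\geq1/\eps$. As $\lambda\geq2$, we can write $G=\Delta_x^NH$ with $\norm{H(t)}_{L^2_x}\leq(2/\lambda)^{2N}\norm{G(t)}_{L^2_x}$. Moreover,
\begin{equation*}
\Big|\Big(\sum_lD_l^2\Big)^N\chi\Big|\leq C\Big(\frac{\tau}{r|t-t'|}\Big)^{2N}\mathbf 1_Q\leq C\Big(\frac Lr\Big)^{2N}\mathbf 1_Q.
\end{equation*}
We integrate by parts, then use the Cauchy-Schwarz inequality and the bounds on the compression and the speed. This gives
\begin{align*}
|\mathcal I(t,t')|&\leq C\Big(\frac Lr\Big)^{2N}\int|H(t,\gamma(t))|\,|G(t',\gamma(t'))|\,d\pi^\sharp\\
&\leq C\Big(\frac{L}{\lambda r}\Big)^{2N}\norm{G(t)}_{L^2_x}\norm{G(t')}_{L^2_x}.
\end{align*}
Since $L/(\lambda r)=100c^{-1}\lambda^{-\eps/2}$, these terms add up to at most $C\lambda^{-1}\norm{G}^2\leq C\delta\norm{G}^2$.
\end{proof}

\subsection{Back to the true curves}

To each $\gamma\in\Gamma$ we assign the first $i$ such that the states of $\gamma$ and $\gamma_i$ at time $t_0$ are within distance $r$. Let $(y,w)$ be the difference of these states, and put $\widetilde\gamma=\gamma_i^{y,w}$.

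By \eqref{cont}, $\gamma=\widetilde\gamma+e$ with $e(t_0)=\dot e(t_0)=0$ and $\tau|\dot e|\leq1/\lambda$. In particular $\norm{e}_I\leq2/\lambda$. Moreover $\pi$ has compression at most $1$ at time $t_0$, and $\chi(y,w)=1$. So the image of $\pi$ under $\gamma\mapsto\widetilde\gamma$ is at most $\widetilde\pi$.

We apply Lemma \ref{shift} to $\widetilde\gamma$ and $e$, and then Minkowski's inequality. Lemma \ref{orth} applies to each function $\mathbf 1_{[t_0,t]}\partial^\beta G$, whose norm is at most $\lambda^{|\beta|}\norm{G}$. We obtain
\begin{equation*}
\norm{Y_IG}_{L^2(\pi)}\leq\sum_\beta c_\beta\Big(\frac2\lambda\Big)^{|\beta|}\sup_{t\in I}\norm{Y_{[t_0,t]}\partial^\beta G}_{L^2(\widetilde\pi)}\leq C\delta^{1/2}\norm{G}\sum_\beta2^{|\beta|}c_\beta.
\end{equation*}
The series converges. This proves $(H_{k+1})$, and Proposition \ref{key} follows. \qed

\subsection{Conclusion of the estimates for $\rho$}

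We return to the measure $\eta$ of Lemma \ref{rep}.

\begin{prop}\label{sq}
For every $G=P_\lambda G$ there is a function $Q_\lambda G(\gamma)\geq0$ with
\begin{equation}\label{Q}
\norm{Q_\lambda G}_{L^2(\eta)}\lesssim\lambda^{-1/2+\eps}\norm{G},
\end{equation}
such that, for all non-overlapping intervals $J_1,\dots,J_m\subset[0,1]$,
\begin{equation}\label{var}
\sum_{l=1}^m\overline Y_{J_l}G(\gamma)\leq\big(m+n_\lambda(\gamma)\big)^{1/2}Q_\lambda G(\gamma).
\end{equation}
\end{prop}

\begin{proof}
Let $S_IG(\gamma)$ be the supremum of $(\sum_l|Y_{J_l}G(\gamma)|^2)^{1/2}$ over finite families of non-overlapping subintervals of $I$. We define
\begin{equation*}
Q_\lambda G(\gamma)=\Big(\sum_{I\in\mathcal P_\lambda(\gamma)}S_IG(\gamma)^2\Big)^{1/2}.
\end{equation*}
Any choice of subintervals $J_l'\subset J_l$ is cut by $\mathcal P_\lambda(\gamma)$ into at most $m+n_\lambda(\gamma)$ pieces. So \eqref{var} follows from the Cauchy-Schwarz inequality.

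For \eqref{Q} we use the Rademacher-Menshov decomposition. Every interval is a union of at most two intervals of $\mathcal D_j$ for each $j$ with $2^j\leq\lambda$, and of a remainder of length at most $2/\lambda$. Hence
\begin{equation*}
S_IG\leq\sum_{2^j\leq\lambda}\Big(2\sum_{J\in\mathcal D_j,\,J\subset I}|Y_JG|^2\Big)^{1/2}+\Big(\frac2\lambda\int_I|G(t,\gamma(t))|^2dt\Big)^{1/2}.
\end{equation*}
Fix a dyadic interval $I$, and let $\Gamma_I=\{\gamma:I\in\mathcal P_\lambda(\gamma)\}$. If $|I|>1/\lambda$, then $I$ is good for all $\gamma\in\Gamma_I$. By Lemmas \ref{rep} and \ref{two}, Proposition \ref{key} then applies to the restriction of $\eta$ to $\Gamma_I$, on every $J\subset I$. If $|I|=1/\lambda$, the Cauchy-Schwarz inequality and \eqref{dual} are enough. In both cases,
\begin{equation*}
\int_{\Gamma_I}(S_IG)^2d\eta\lesssim\log^2(2\lambda)\,\delta\,\norm{G}^2_{L^2(I\times\T^d)}.
\end{equation*}
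Summing over all dyadic $I$ with $|I|\geq1/\lambda$ costs one more factor $\log(2\lambda)$. As $\log^3(2\lambda)\,\delta\lesssim\lambda^{-1+2\eps}$, this proves \eqref{Q}.
\end{proof}

Take $G=P_\lambda\rho$ in \eqref{dual}, and use \eqref{var} with $m=1$. Since $n_\lambda\geq1$, we get
\begin{equation*}
\norm{P_\lambda\rho}^2\leq\int(2n_\lambda)^{1/2}Q_\lambda G\,d\eta\lesssim\nu_\lambda^{1/2}\lambda^{-1/2+\eps}\norm{P_\lambda\rho},
\end{equation*}
that is
\begin{equation}\label{rho}
\norm{P_\lambda\rho}\lesssim\lambda^{-1/2+\eps}\,\nu_\lambda^{1/2}.
\end{equation}
With Lemma \ref{count}, this recovers any exponent below $1/4$.

\section{End of the proof of Theorem 1}

We now apply Proposition \ref{sq} to the force. Put
\begin{equation*}
q_\mu=\sum_\beta c_\beta\,\mu^{-|\beta|}Q_\mu\partial^\beta E_\mu.
\end{equation*}
By \eqref{Q},
\begin{equation*}
\norm{q_\mu}_{L^2(\eta)}\lesssim\mu^{-1/2+\eps}\norm{E_\mu}\lesssim\mu^{-1/2-s+\eps}.
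\end{equation*}
By \eqref{dual}, a subsequence of the partial sums of $\sum_\mu E_\mu(t,\gamma(t))$ converges to $E(t,\gamma(t))$ in $L^1(I_\gamma)$, for $\eta$-almost every $\gamma$. For such $\gamma$ we have $\overline Y_IE_>\leq\sum_{\mu>1/\delta}A_{\mu,I}$ for all $I$, and therefore
\begin{equation*}
\Theta_{\lambda,I}\leq\sum_\mu\min(1,\mu\delta_\lambda)A_{\mu,I}.
\end{equation*}
We sum over $I\in\mathcal B_j(\gamma)$, a family of at most $n_\lambda(\gamma)$ intervals. Using \eqref{var} at frequency $\mu$, we find
\begin{equation*}
\sum_{I\in\mathcal B_j}\Theta_{\lambda,I}\leq\sum_\mu\min(1,\mu\delta_\lambda)\,(n_\lambda+n_\mu)^{1/2}q_\mu.
\end{equation*}
Integration in $\gamma$ gives
\begin{equation}\label{rec}
w_\lambda\lesssim\sum_\mu\min(1,\mu\lambda^{\eps-1})\,\mu^{-1/2-s+\eps}\,(\nu_\lambda+\nu_\mu)^{1/2}.
\end{equation}

Suppose that $\nu_\mu\lesssim\mu^\theta$ for all $\mu$, with $0\leq\theta\leq\frac12+\eps$. In \eqref{rec}, the terms with $\mu\geq\lambda$ are bounded by multiples of $\mu^{-1/2-s+\eps+\theta/2}$, and this exponent is negative. The terms with $\mu<\lambda$ are bounded by multiples of $\lambda^{\eps-1+\theta/2}\mu^{1/2-s+\eps}$, where the exponent of $\mu$ is positive. Both sums are geometric, so
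\begin{equation*}
w_\lambda\lesssim\lambda^{-1/2-s+2\eps+\theta/2}.
\end{equation*}
By \eqref{nuw}, we conclude that $\nu_\lambda\lesssim\lambda^{\theta'}$ for all $\lambda$, where
\begin{equation*}
\theta'=\frac{1-2s+\theta}{4}+\frac{3\eps}{2}.
\end{equation*}
Lemma \ref{count} allows us to start from $\theta=\frac12+\eps$. The iterates of $\theta\mapsto\theta'$ decrease to the fixed point $\frac{1-2s}{3}+2\eps$. After finitely many steps we thus have $\nu_\lambda\lesssim\lambda^{(1-2s)/3+4\eps}$, and \eqref{rho} becomes
\begin{equation*}
\norm{P_\lambda\rho}\lesssim\lambda^{-(1+s)/3+3\eps}.
\end{equation*}
Since $\eps$ is arbitrarily small, Theorem \ref{T1} is proved. \qed

\section{Optimality and self-consistent fields}

\subsection{Proof of Theorem 2}

It suffices to treat $d=1$. In higher dimension, we use the field $(E(t,x_1),0,\dots,0)$ and multiply the solution by a cutoff in $(v_2,\dots,v_d)$.

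If $s\geq1/2$, take $E=0$ and the initial datum $\chi(v)\sum_{n\geq1}n^{-2}(1+\cos2^nx)$, where $\chi\geq0$ is smooth, nonzero and compactly supported. Then $\norm{P_{2^n}\rho}^2$ is of order $n^{-4}2^{-n}$, which proves the result.

Let now $0\leq s<1/2$. We use periodic kicks, as in the standard map \cite{Chi}, to refocus a positive mass of particles many times.

\medskip
\noindent\emph{The field.} For $n\geq n_0$, with $n_0$ large, put
\begin{equation*}
\lambda=2^n,\qquad\tau=\lambda^{-(1-2s)/3},\qquad\kappa=\frac1{\lambda\tau}=\lambda^{-2(1+s)/3},\qquad t_n=1-\frac2n.
\end{equation*}
The intervals $I_n=[t_n,t_n+n^{-2}]$ are disjoint, and much longer than $\tau$. Let $h$ be smooth, odd and $2\pi$-periodic, with $h(y)=y$ on $[-1,1]$. We define
\begin{equation*}
E(t,x)=-\tau^{-1}h(\lambda x)\qquad\text{if }t\in I_n\text{ and }\dist(t,t_n+\tau\Z)\leq1/\lambda,
\end{equation*}
and $E=0$ at all other times. The pulses in $I_n$ have a total duration of order $n^{-2}\kappa$. Hence
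\begin{equation*}
\int_{I_n}\norm{E}_{H^s}^2dt\lesssim n^{-2}\kappa\tau^{-2}\lambda^{2s}=n^{-2},\qquad\int_{I_n}\norm{E}_{L^\infty}dt\lesssim n^{-2}\kappa\tau^{-1}\leq n^{-2}.
\end{equation*}
So $E\in L^2_tH^s_x\cap L^1_tL^\infty_x$. On compact subintervals of $[0,1)$ the field is uniformly Lipschitz in $x$, and its flow is classical and preserves volume.

\medskip
\noindent\emph{Stable periodic orbits.} On $I_n$ we use the variables $y=\lambda x$, $\theta=(t-t_n)/\tau$ and $p=dy/d\theta=v/\kappa$. The equation of motion becomes
\begin{equation}\label{kick}
y''=-\kappa^{-1}h(y)\,\mathbf 1_{\{\dist(\theta,\Z)\leq\kappa\}}.
\end{equation}
Consider the solution with $y(0)=0$ and $y'(0)=p$, where $|p|\leq1/(2\kappa)$. It satisfies $|y|\leq1/2$ on $[0,\kappa]$, so the equation is linear there. We find $y(1/2)=ap$, with
\begin{equation*}
a=\sqrt\kappa\sin\sqrt\kappa+(\tfrac12-\kappa)\cos\sqrt\kappa\longrightarrow\tfrac12\qquad\text{as }n\to\infty.
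\end{equation*}
Let $p_j=\pi j/a$, for those $j\in\Z$ with $|p_j|\leq1/(2\kappa)$, and let $y_j$ be the corresponding solution. The function $2\pi j-y_j(1-\theta)$ also solves \eqref{kick}, with the same data at $\theta=1/2$. It therefore equals $y_j$. It follows that $y_j(\theta+1)=y_j(\theta)+2\pi j$, and that $\dist(y_j,2\pi\Z)\leq1/2$ during every pulse.

Let $y$ be another solution of \eqref{kick}. As long as $|y-y_j|\leq1/4$, the difference $z=y-y_j$ solves exactly the linear equation
\begin{equation*}
z''=-\kappa^{-1}z\,\mathbf 1_{\{\dist(\theta,\Z)\leq\kappa\}}.
\end{equation*}
Its propagator is bounded on $[0,1]$, uniformly in $\kappa$. Its monodromy matrix has determinant $1$ and tends, as $\kappa\to0$, to
\begin{equation*}
\begin{pmatrix}1&0\\-1&1\end{pmatrix}\begin{pmatrix}1&1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-1&1\end{pmatrix}=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\end{equation*}
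For $n\geq n_0$, the eigenvalues of this matrix thus lie on the unit circle, close to $\pm i$, and its powers are uniformly bounded. So there is $c\in(0,1)$, independent of $n$ and $j$, such that every solution starting within distance $c$ of $(0,p_j)$ satisfies $|y-y_j|\leq1/4$ for all $\theta\geq0$.

\medskip
\noindent\emph{The solution.} In the $(y,p)$ plane, consider the disjoint discs of radius $c$ centred at the points $(2\pi m,p_j)$, $m\in\Z$. Let $f_n$ be the solution of \eqref{V} on $[0,1)$ that equals the indicator of their union at time $t_n$, and let $\rho_n$ be its density.

The torus carries a number of discs of order $\lambda/\kappa$, each of area $\pi c^2\kappa/\lambda$ in the variables $(x,v)$. So the mass of $f_n$ is bounded below, uniformly in $n$. During the pulses of $I_n$, we have $\cos(\lambda x)\geq\cos(3/4)$ on the support of $f_n$. Consequently,
\begin{equation*}
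\norm{P_{2^n}\rho_n}^2\gtrsim n^{-2}\kappa=n^{-2}\,2^{-2n(1+s)/3}.
\end{equation*}
The velocity supports of the $f_n$ are uniformly bounded, because $E\in L^1_tL^\infty_x$.

Finally, let $f=\sum_n\xi_nn^{-2}f_n$, where the $\xi_n$ are independent and uniform in $\{0,1\}$. This is a bounded non-negative solution. Whatever the values of the other coefficients, at least one of the two values of $\xi_n$ gives
\begin{equation*}
\norm{P_{2^n}\rho}\geq\tfrac12n^{-2}\norm{P_{2^n}\rho_n}.
\end{equation*}
This inequality thus has probability at least $1/2$ for each $n$. By Fatou's lemma, some choice of the $\xi_n$ satisfies it for infinitely many $n$. For this choice, $\rho\notin L^2_tH^\sigma_x$ when $\sigma>(1+s)/3$. \qed

\subsection{Proof of Corollary 1}

The first statement is Theorem \ref{T1} with $s=0$, together with Remark \ref{Rloc}.

For the second one, the usual interpolation between the bound on $f$ and the kinetic energy gives $\rho\in L^\infty_tL^{5/3}_x$. By elliptic regularity and the Sobolev embedding, $E$ is locally in $L^\infty_tW^{1,5/3}_x\subset L^\infty_tH^{7/10}_x$. We conclude in the same way, since $\sigma(7/10)=1/2$.

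For the third one, let $\sigma_*$ be the supremum of the $\sigma\leq1/2$ such that $\rho\in L^2_tH^\sigma_x$. Theorem \ref{T1} with $s=0$ gives $\sigma_*\geq1/3$, which is enough if $\alpha\leq2/3$. If $\alpha>2/3$, then $E\in L^2_tH^s_x$ for all $s$ with $0\leq s<\sigma_*+\alpha-1$, and this range is not empty. Applying Theorem \ref{T1} again, we get
\begin{equation*}
\sigma_*\geq\min\Big(\frac{\sigma_*+\alpha}{3},\frac12\Big).
\end{equation*}
Hence $\sigma_*\geq\frac12\min(\alpha,1)$. \qed

\end{document}
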